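\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Twists of ordinary elliptic curves]{Several classes of ordinary elliptic curves whose twists have unbounded rank over $\mathbb F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

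\begin{abstract}
Tate and Shafarevich proved that the quadratic twists of a supersingular elliptic curve have unbounded rank over $\F_p(t)$. For ordinary curves, unboundedness was known only when both the curve and the field of constants are allowed to vary. In this paper, we use Gauss sums and an action of $\SL_2$ to find Frobenius eigenvalues of large multiplicity on an explicit hyperelliptic curve. We deduce that the quadratic twists of every ordinary elliptic curve over $\F_q$ with complex multiplication by $\Q(\sqrt{-d})$, $d\in\{3,4,8,20,24\}$, have unbounded rank over $\F_q(t)$. For the congruent number curves and the curves $X^3+Y^3=D(t)$ we write down the independent points. In characteristics $2$ and $3$ we obtain unboundedness for every ordinary elliptic curve. In particular, isotrivial ordinary elliptic curves over $\F_p(t)$ have unbounded rank for every prime $p\not\equiv 23\pmod{24}$.
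\end{abstract}
\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ and $E$ an elliptic curve over $\F_q$. The curve $E$ is called \emph{ordinary} if it has a point of order $p$ over $\overline{\F}_q$, and \emph{supersingular} otherwise. If $E$ is ordinary, then $\End(E)\otimes\Q$ is an imaginary quadratic field, which we call the \emph{CM field} of $E$. Every separable quadratic extension of the rational function field $\F_q(t)$ defines a \emph{quadratic twist} of $E$. If $p$ is odd and $E$ is given by $Y^2=f(X)$, these twists are the curves
$$E^{(D)}:\ D(t)\,Y^2=f(X),\qquad D(t)\in \F_q[t]\setminus\{0\}.$$
They are \emph{isotrivial}, that is, their $j$-invariant is constant. The group $E^{(D)}(\F_q(t))$ is finitely generated, and its rank is called the rank of the twist.

It is a well-known open question whether the quadratic twists of an elliptic curve over $\Q$ can have arbitrarily large rank. Over function fields of positive characteristic, the following results on unbounded ranks are known.

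(1) For odd $p$, Tate and Shafarevich \cite{TS} proved in 1967 that the quadratic twists of a supersingular curve have unbounded rank over $\F_p(t)$. Elkies \cite{El} treated $p=2$. Other twists of supersingular curves were studied in \cite{BGST, GU, Gu}, and twists of supersingular abelian varieties in \cite[Remark 6.1]{BC}.

(2) Ulmer \cite{U1} proved that non-isotrivial elliptic curves over $\F_p(t)$ have unbounded rank.

(3) Bouw, Diem and Scholten \cite{BDS} proved that isotrivial ordinary elliptic curves over $\overline{\F}_p(t)$ have unbounded rank, assuming Artin's primitive root conjecture when $p$ is odd. Diem and Scholten \cite{DS} removed this assumption. In these constructions the ordinary curve and the field of constants both change with the required rank.

One case is missing from this list, and from the table of known cases in \cite{BDS}: \emph{do isotrivial ordinary elliptic curves over $\F_q(t)$ have unbounded rank when $q$ is fixed?} Since there are only finitely many $j$-invariants in $\F_q$, this asks for a single ordinary curve whose twists have unbounded rank. To the best of our knowledge, no such curve has been found for any $q$. The standard constructions do not apply, because they use curves with supersingular Jacobians, which have no nonconstant maps to an ordinary elliptic curve. For instance, Griffon and Ulmer \cite{GU} showed that $Y^2=X^3+t^{p^n}-t$ can have large rank when $p\equiv 5\pmod 6$, but has rank $0$ when $p\equiv1\pmod 6$.

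Let $n$ be a positive integer and $Q=q^n$. We define
\begin{equation}\label{D}
D_Q(t)=\frac{t^{Q^2}-t}{t^Q-t}=(t^Q-t)^{Q-1}+1\in\F_p[t].
\end{equation}
This is a squarefree polynomial of degree $Q^2-Q$. It is one of Dickson's invariants \cite{Di} of the general linear group in two variables.

In this paper, we show that certain quotients of Gauss sums give Frobenius eigenvalues of large multiplicity on the curve $y^2=D_Q(t)$ over $\F_q$. Together with a second construction in small characteristic, this answers the question affirmatively in the following cases.

(1) If $E/\F_q$ is ordinary with CM field $\Q(\sqrt{-3})$, $\Q(\sqrt{-1})$, $\Q(\sqrt{-2})$, $\Q(\sqrt{-5})$ or $\Q(\sqrt{-6})$, then
$$\rank E^{(D_Q)}(\F_q(t))\geq q^n/n$$
for every $n$ divisible by $240$ (Theorem \ref{five}).

(2) The congruent number curve $2D_QY^2=X^3-X$ for $p\equiv 1\pmod 4$, and the curves $D_QY^2=X^3+1$ and $X^3+Y^3=D_Q$ for $p\equiv1\pmod 3$, have rank at least $2(q^n-1)/n$ for every $n$. The independent points are explicit (Theorem \ref{points}).

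(3) If $p=2$ or $3$, the quadratic twists of every ordinary elliptic curve over $\F_q$ have unbounded rank (Theorem \ref{small}).

Hence the answer is yes over $\F_p(t)$ for all $p\not\equiv23\pmod{24}$, and over $\F_{p^2}(t)$ for all $p\not\equiv71,119\pmod{120}$ (Theorem \ref{main}). We do not settle the remaining primes. For ordinary abelian varieties in place of elliptic curves, we obtain examples over $\F_p(t)$ for every $p$ (Corollary \ref{av} and Theorem \ref{small}).

The rest of the paper has four sections. Section 2 recalls what we need about Gauss sums, Frobenius eigenvalues and ordinary curves. Section 3 bounds the multiplicities of the eigenvalues of $y^2=D_Q(t)$ from below. Section 4 applies this to ranks and treats $p=2,3$. Section 5 lists what remains open.

We fix a prime $\ell\neq p$ and embeddings of $\overline{\Q}$ into $\mathbb C$, $\overline{\Q}_\ell$ and $\overline{\Q}_p$. The following notation is used throughout.

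\medskip
\begin{tabular}{ll}
$q=p^e,\ Q=q^n$ & powers of a prime $p$,\\
$\psi$ & the character $c\mapsto\exp(2\pi\sqrt{-1}\,\Tr_{Q/p}(c)/p)$ of $\F_Q$,\\
$\chi$ & a multiplicative character of $\F_Q$,\\
$\eta$ & the quadratic character of $\F_Q$, for odd $p$,\\
$\Nm$ & the norm map of an extension of finite fields,\\
$I_q(n)$ & the number of monic irreducible polynomials of degree $n$ over $\F_q$,\\
$\ord$ & the valuation of $\overline{\Q}_p$ with $\ord(p)=1$,\\
$\langle x\rangle$ & the fractional part of a real number $x$,\\
$\zeta_d$ & a primitive $d$-th root of unity in $\overline{\Q}$,\\
$\Gamma$ & the group $\SL_2(\F_Q)$.
\end{tabular}

\section{Preliminaries}

\subsection{Gauss sums}
In this subsection $p$ is odd. The \emph{Gauss sum} of $\chi$ is $G(\chi)=\sum_{x\in\F_Q^*}\chi(x)\psi(x)$. It has absolute value $\sqrt Q$ if $\chi\neq1$. The next two lemmas are classical; see \cite[Chapter 11]{BEW}.

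\begin{lem}[Davenport--Hasse]\label{DH}
If $\chi\neq 1$ and $\chi\circ\Nm$ is its lift to $\F_{Q^k}$, then $-G(\chi\circ\Nm)=(-G(\chi))^k$.
\end{lem}

\begin{lem}[Stickelberger]\label{St}
Let $Q=p^f$, and let $\omega$ be the Teichm\"uller character of $\F_Q^*$, which has order $Q-1$. For every integer $b$,
$$\ord G(\omega^{-b})=\sum_{i=0}^{f-1}\Big\langle \frac{bp^i}{Q-1}\Big\rangle .$$
\end{lem}

For $\chi\notin\{1,\eta\}$, put
\begin{equation}\label{lambda}
\lambda(\chi)=-\sum_{u\in\F_Q^*}\chi(u)\eta(1+u)=-\chi(-1)\frac{G(\chi)G(\eta)}{G(\chi\eta)},
\end{equation}
where $\eta(0)=0$. The second equality is the usual expression of a Jacobi sum by Gauss sums. If $\chi$ has order $d$, then $\lambda(\chi)\in\Z[\zeta_d]$ and $\lambda(\chi)\overline{\lambda(\chi)}=Q$.

\begin{lem}\label{jacobi}
Let $Q=p^f$ and $\chi=\omega^{-b}\notin\{1,\eta\}$.

(a) The lift of $\chi$ to $\F_{Q^k}$ satisfies $\lambda(\chi\circ\Nm)=\lambda(\chi)^k$.

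(b) $\ord\lambda(\chi)$ is the number of $i\in\{0,\ldots,f-1\}$ with $\langle bp^i/(Q-1)\rangle>1/2$.
\end{lem}

\begin{proof}
The quadratic character of $\F_{Q^k}$ is $\eta\circ\Nm$, and $\Nm(-1)=(-1)^k$. So (a) follows from \eqref{lambda} and Lemma \ref{DH}. Put $x_i=bp^i/(Q-1)$. As $p$ is odd, Lemma \ref{St} gives
$$\ord\lambda(\chi)=\sum_{i=0}^{f-1}\Big(\langle x_i\rangle+\frac12-\Big\langle x_i+\frac12\Big\rangle\Big).$$
We have $\langle x_i\rangle\neq1/2$ because $\chi\neq\eta$. The $i$-th term is $0$ if $\langle x_i\rangle<1/2$ and $1$ otherwise.
\end{proof}

\subsection{Frobenius eigenvalues and ranks}
A curve given by an affine equation always means its smooth projective model. For an abelian variety $A/\F_q$, let $V(A)=T_\ell(A)\otimes\overline{\Q}_\ell$. For a curve $C/\F_q$, let $V(C)=V(\Jac C)$; morphisms of curves act on these spaces by push-forward. The $q$-power Frobenius endomorphism $F$ acts semisimply on $V(A)$ and $V(C)$. We call its eigenvalues the \emph{eigenvalues of $A$ and $C$ over $\F_q$}, and denote the multiplicity of $\alpha$ by $\mu_A(\alpha)$ and $\mu_C(\alpha)$. By Weil's theorem,
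\begin{equation}\label{weil}
\#C(\F_{q^k})=q^k+1-\sum_\alpha \mu_C(\alpha)\alpha^k .
\end{equation}
A nonconstant morphism $C\to C'$ induces a surjection $V(C)\to V(C')$. It commutes with the Frobenius of any finite field over which the morphism is defined. If $C'=C/H$ for a finite group $H$, it restricts to an isomorphism $V(C)^H\cong V(C')$.

The next lemma is the starting point of \cite{TS}; see also \cite[Section 1]{BDS}.

\begin{lem}\label{rank}
Let $C\to\mathbb P^1$ be a separable double cover over $\F_q$, let $A$ be an abelian variety over $\F_q$, and let $A'$ be the quadratic twist of $A$ by $\F_q(C)/\F_q(t)$. Then
$$\rank A'(\F_q(t))=\rank\Hom_{\F_q}(\Jac C,A)=\sum_\alpha \mu_A(\alpha)\mu_C(\alpha).$$
\end{lem}

\begin{proof}
We have $A(\F_q(C))\otimes\Q\cong\Hom_{\F_q}(\Jac C,A)\otimes\Q$, since $A(\F_q)$ is finite. The covering involution acts as $-1$ on $\Jac C$, so this whole space is the $(-1)$-eigenspace, which is $A'(\F_q(t))\otimes\Q$. The second equality is Tate's theorem \cite[Theorem 1]{Ta}.
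\end{proof}

Suppose now that the additive group $\F_Q$ acts on $C/\F_q$ by automorphisms $\tau_c$ with $F\tau_c=\tau_{c^q}F$. Then
$$V(C)=\bigoplus_{\beta\in\F_Q}V_\beta,\qquad V_\beta=\{v:\tau_cv=\psi(\beta c)v\text{ for all }c\in\F_Q\}.$$
Since $\psi(\beta^qc^q)=\psi(\beta c)$, we have $FV_\beta=V_{\beta^q}$. This decomposition is a standard tool for Artin--Schreier curves \cite{Ka, GU, BC}. We use it in the following form.

\begin{lem}\label{orbit}
Let $\beta_1,\ldots,\beta_r\in\F_Q$ be pairwise nonconjugate over $\F_q$, of degrees $f_1,\ldots,f_r$. If $\alpha^{f_i}$ is an eigenvalue of $F^{f_i}$ on $V_{\beta_i}$ for every $i$, then $\mu_C(\alpha)\geq r$.
\end{lem}

\begin{proof}
Take $0\neq v_i\in V_{\beta_i}$ with $F^{f_i}v_i=\alpha^{f_i}v_i$, and put $w_i=\sum_{k=0}^{f_i-1}\alpha^{-k}F^kv_i$. Then $Fw_i=\alpha w_i$. The vectors $F^kv_i$ with $0\le k<f_i$ are nonzero and lie in distinct summands $V_\beta$. Hence $w_1,\ldots,w_r$ are linearly independent.
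\end{proof}

\subsection{Ordinary elliptic curves}
An ordinary elliptic curve $E/\F_q$ has two distinct eigenvalues $\alpha,\bar\alpha\in\Z_p$, with $\ord\alpha=0$ and $\ord\bar\alpha=e$. We call $\alpha$ the \emph{unit root}. The CM field of $E$ is $\Q(\alpha)$, and $p$ splits in it. The following facts go back to Deuring; see \cite{De} and \cite[Theorems 4.1 and 4.2]{Wa}.

\begin{lem}\label{deuring}
(a) Every integer $a$ with $p\nmid a$ and $a^2<4q$ is the trace of Frobenius of an ordinary elliptic curve over $\F_q$.

(b) An ordinary elliptic curve is isogenous over $\overline{\F}_q$ to curves with infinitely many different $j$-invariants.

(c) If an elliptic curve over $\Q$ has complex multiplication by $K$ and good reduction at a prime $p$ that splits in $K$, then its reduction is ordinary with CM field $K$.
\end{lem}

\section{Frobenius eigenvalues of the curve $y^2=D_Q(t)$}

In this section $p$ is odd. For a divisor $m\geq2$ of $Q-1$, consider the curve
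$$C_{Q,m}:\ y^m=D_Q(t)$$
over $\F_q$. It is geometrically irreducible because $D_Q$ is squarefree. We write $C_Q=C_{Q,2}$. Only the explicit points of Section 4.2 require another value of $m$.

\begin{lem}\label{action}
The group $\Gamma$ acts on $C_{Q,m}$ by the automorphisms
$$\begin{pmatrix}a&b\\a'&b'\end{pmatrix}:\ (t,y)\longmapsto\Big(\frac{at+b}{a't+b'},\ \frac{y}{(a't+b')^{Q(Q-1)/m}}\Big),$$
which are defined over $\F_Q$. The quotient $C_{Q,m}/\Gamma$ has genus $0$. In particular, $V(C_{Q,m})^\Gamma=0$.
\end{lem}

\begin{proof}
Put $t'=(at+b)/(a't+b')$. Since the entries lie in $\F_Q$ and the determinant is $1$,
\begin{equation}\label{transform}
t'^{\,Q^k}-t'=\frac{t^{Q^k}-t}{(a't+b')^{Q^k+1}}\quad(k\geq1),\qquad\text{so}\qquad D_Q(t')=\frac{D_Q(t)}{(a't+b')^{Q(Q-1)}}.
\end{equation}
Thus the formula defines an automorphism of $C_{Q,m}$. It defines a group action because $a't+b'$ satisfies the usual cocycle relation.

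First let $m=Q-1$. Only $\pm I$ can fix the function $t$, and $-I$ sends $y$ to $-y$. So $\Gamma$ acts faithfully, and the quotient map has degree $|\Gamma|=Q^3-Q$. By \eqref{transform}, the function
$$w=\frac{y^{Q+1}}{(t^Q-t)^Q}$$
is $\Gamma$-invariant. We have
$$w^{Q-1}=\frac{D_Q(t)^{Q+1}}{(t^Q-t)^{Q(Q-1)}}.$$
The numerator and denominator are coprime, of degrees $Q^3-Q$ and $Q^3-Q^2$. Hence $w^{Q-1}$ has degree $Q^3-Q$ on the $t$-line and degree $(Q-1)(Q^3-Q)$ on $C_{Q,Q-1}$. Therefore $w$ has degree $Q^3-Q$, and the field of invariants is $\overline{\F}_q(w)$.

For general $m$, the map $(t,y)\mapsto(t,y^{(Q-1)/m})$ from $C_{Q,Q-1}$ to $C_{Q,m}$ is $\Gamma$-equivariant. So the function field of $C_{Q,m}/\Gamma$ is contained in $\overline{\F}_q(w)$, and L\"uroth's theorem applies.
\end{proof}

Let $U$ and $U^-$ be the upper and lower triangular unipotent subgroups of $\Gamma$. They are conjugate and together generate $\Gamma$. The group $U$ acts by the translations $\tau_c$. We also need the dilations $h_\nu$:
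$$\tau_c(t,y)=(t+c,y)\quad(c\in\F_Q),\qquad h_\nu(t,y)=(\nu t,y)\quad(\nu\in\F_Q^*).$$
These are automorphisms of $C_{Q,m}$ over $\F_Q$ by \eqref{D}. They satisfy $F\tau_c=\tau_{c^q}F$ and $h_\nu\tau_c=\tau_{\nu c}h_\nu$. The map $(t,y)\mapsto(t^Q-t,y)$ identifies $C_Q/U$ with
$$B_Q:\ y^2=x^{Q-1}+1 .$$
The eigenvalues of this curve are well known, and we recall the computation.

\begin{lem}\label{base}
The eigenvalues of $B_Q$ over $\F_Q$ are the $Q-3$ numbers $\lambda(\chi)$, where $\chi$ runs over the characters of $\F_Q^*$ other than $1$ and $\eta$.
\end{lem}

\begin{proof}
For $u\in\F_{Q^k}^*$, the equation $x^{Q-1}=u$ has $\sum_\chi\chi(\Nm u)$ solutions in $\F_{Q^k}$, where the sum runs over all characters of $\F_Q^*$. The curve has two rational points at infinity. Separating the term $x=0$, we get
$$\#B_Q(\F_{Q^k})=2+Q^k+1+\sum_\chi\sum_{u\in\F_{Q^k}^*}\chi(\Nm u)\,\eta(\Nm(1+u)).$$
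The inner sum is $-1$ for $\chi=1$ and for $\chi=\eta$. For the other $\chi$ it is $-\lambda(\chi)^k$ by Lemma \ref{jacobi}(a). Now compare with \eqref{weil}.
\end{proof}

\begin{thm}\label{mult}
Let $q$ be odd and $Q=q^n$. Suppose that $\alpha^n=\lambda(\chi)$ for some character $\chi\notin\{1,\eta\}$ of $\F_Q^*$. Then $\alpha$ is an eigenvalue of $C_Q$ over $\F_q$, and
$$\mu_{C_Q}(\alpha)\geq I_q(n).$$
\end{thm}

\begin{proof}
Let $W\subset V(C_Q)$ be the eigenspace of $F^n$ for $\lambda(\chi)$. The elements of $\Gamma$ and the $h_\nu$ are defined over $\F_Q$, so they commute with $F^n$ and preserve $W$. Hence $W=\bigoplus_\beta W_\beta$, where $W_\beta=W\cap V_\beta$. Since $V_0=V(C_Q)^U\cong V(B_Q)$, Lemma \ref{base} gives $W_0\neq0$.

Suppose that $W=W_0$. Then $U$ lies in the kernel of the action of $\Gamma$ on $W$. This kernel is normal, so it also contains $U^-$ and is equal to $\Gamma$. Thus $0\neq W\subset V(C_Q)^\Gamma$, which contradicts Lemma \ref{action}. Therefore $W_\beta\neq0$ for some $\beta\neq0$. From $h_\nu\tau_c=\tau_{\nu c}h_\nu$ we get $h_\nu W_\beta=W_{\beta/\nu}$. It follows that $W_\beta\neq0$ for every $\beta\in\F_Q$.

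So $\alpha^n$ is an eigenvalue of $F^n$ on every $V_\beta$. There are $I_q(n)$ conjugacy classes of elements of degree $n$ over $\F_q$, and Lemma \ref{orbit} completes the proof.
\end{proof}

Fewer than $2q^{n/2}$ elements of $\F_Q$ lie in a proper subfield containing $\F_q$. Hence
\begin{equation}\label{Iq}
I_q(n)\geq \frac{q^n}{2n}\qquad(q\geq3,\ n\geq4).
\end{equation}
For an abelian variety $A/\F_q$, let $A^{(D_Q)}$ denote its quadratic twist by $\F_q(C_Q)/\F_q(t)$.

\begin{cor}\label{av}
Let $q$ be odd.

(a) Let $A$ be an abelian variety over $\F_q$. Suppose that, for some $d\geq3$ prime to $p$, there is a nonzero homomorphism over $\overline{\F}_q$ from the Jacobian of $y^2=x^d+1$ to $A$. Then there is an $n_0$ such that $\rank A^{(D_Q)}(\F_q(t))\geq I_q(n)$ whenever $n_0\mid n$.

(b) Let $p\geq5$ and $q=p$. Then $A=\Jac(B_p)$ is an ordinary abelian variety over $\F_p$, and $\rank A^{(D_Q)}(\F_p(t))\geq (p-3)I_p(n)$ for every $n$.
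\end{cor}

\begin{proof}
(a) Choose $n_0$ so that $d\mid q^{n_0}-1$ and the homomorphism is defined over $\F_{q^{n_0}}$. If $n_0\mid n$, then $B_Q$ covers $y^2=x^d+1$, so $A$ and $B_Q$ have a common eigenvalue over $\F_Q$. By Lemma \ref{base}, some eigenvalue $\alpha$ of $A$ over $\F_q$ satisfies $\alpha^n=\lambda(\chi)$. Apply Theorem \ref{mult} and Lemma \ref{rank}.

(b) By Lemmas \ref{base} and \ref{jacobi}(b), each of the $p-3$ eigenvalues of $A$ has valuation $0$ or $1$. So $A$ is ordinary. By Lemma \ref{jacobi}(a), Theorem \ref{mult} applies to all of these eigenvalues for every $n$.
\end{proof}

\begin{rem}
Taking $d=4$ and $d=3$ in part (a), we see that the quadratic twists of $Y^2=X^3-X$ and of $Y^2=X^3+1$ have unbounded rank over $\F_p(t)$ for every prime $p\geq5$. At the supersingular primes this is the theorem of Tate and Shafarevich.
\end{rem}

\section{Ranks of twists of ordinary elliptic curves}

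\subsection{Five CM fields}
For $d\in\{3,4,8,20,24\}$, let $K_d=\Q(\sqrt{-d})\subset\Q(\zeta_d)$. Let $H_d\subset(\Z/d\Z)^*$ be the kernel of the Kronecker symbol $(\frac{-d}{\cdot})$. The automorphism $\sigma_a:\zeta_d\mapsto\zeta_d^a$ fixes $K_d$ if and only if $a\in H_d$. A prime $p$ splits in $K_d$ if and only if $p\nmid d$ and $p \bmod d\in H_d$; such a prime is odd. In Table 1, $r$ is the exponent of $H_d$, and $w$ is the number of roots of unity in $\Q(\zeta_d)$.

\begin{center}\small
Table 1. The five CM fields\\[3pt]
\begin{tabular}{cccccc}
\hline
$d$ & $K_d$ & $H_d$ & $r$ & $w$ & $n_0=rw$\\
\hline
$3$ & $\Q(\sqrt{-3})$ & $\{1\}$ & $1$ & $6$ & $6$\\
$4$ & $\Q(\sqrt{-1})$ & $\{1\}$ & $1$ & $4$ & $4$\\
$8$ & $\Q(\sqrt{-2})$ & $\{1,3\}$ & $2$ & $8$ & $16$\\
$20$ & $\Q(\sqrt{-5})$ & $\{1,3,7,9\}$ & $4$ & $20$ & $80$\\
$24$ & $\Q(\sqrt{-6})$ & $\{1,5,7,11\}$ & $2$ & $24$ & $48$\\
\hline
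\end{tabular}
\end{center}

The table shows that in all five cases
\begin{equation}\label{half}
H_d=\{a\in(\Z/d\Z)^*:\ \langle a/d\rangle<1/2\}.
\end{equation}
This coincidence is familiar from the study of elliptic factors of Fermat Jacobians \cite{Ko}. We need the following consequence.

\begin{lem}\label{cm}
Let $E/\F_q$ be ordinary with CM field $K_d$ and unit root $\alpha$, and let $n_0\mid n$. Then there is a character $\chi$ of $\F_Q^*$ of order $d$ with $\alpha^n=\lambda(\chi)$ and $\bar\alpha^n=\lambda(\bar\chi)$.
\end{lem}

\begin{proof}
Since $p$ splits in $K_d$, we have $p\in H_d$ and $q^r\equiv1\pmod d$. Let $\chi_0=\omega^{-(q^r-1)/d}$, a character of $\F_{q^r}^*$ of order $d$, and put
$$\rho=\lambda(\chi_0)/\alpha^r\in\Q(\zeta_d).$$
For $a\in(\Z/d\Z)^*$, the definition \eqref{lambda} gives $\sigma_a\lambda(\chi_0)=\lambda(\chi_0^a)$. All the residues $ap^i$ lie in the coset $aH_d$. So by Lemma \ref{jacobi}(b) and \eqref{half},
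$$\ord\sigma_a\lambda(\chi_0)=\begin{cases}0&\text{if }a\in H_d,\\ er&\text{otherwise.}\end{cases}$$
The same formula holds for $\sigma_a\alpha^r$, because $\sigma_a\alpha$ is $\alpha$ in the first case and $\bar\alpha$ in the second. Hence $\rho$ is a unit at every prime above $p$. It is a unit at every other prime, because $\lambda(\chi_0)$ and $\alpha^r$ are algebraic integers dividing $q^r$. All its conjugates have absolute value $1$. By Kronecker's theorem $\rho$ is a root of unity, so $\rho^w=1$.

Write $n=rk$, where $w\mid k$, and let $\chi$ be the lift of $\chi_0$ to $\F_Q$. By Lemma \ref{jacobi}(a), $\lambda(\chi)=\lambda(\chi_0)^k=\alpha^n$. Complex conjugation gives the second equality.
\end{proof}

\begin{thm}\label{five}
Let $E$ be an ordinary elliptic curve over $\F_q$ with CM field $K_d$, where $d\in\{3,4,8,20,24\}$. Let $n$ be a multiple of the number $n_0$ in Table 1, for instance a multiple of $240$. Then $E^{I_q(n)}$ is an isogeny factor of $\Jac(C_Q)$ over $\F_q$, and
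$$\rank E^{(D_Q)}(\F_q(t))\geq 2I_q(n)\geq \frac{q^n}{n}.$$
\end{thm}

\begin{proof}
By Lemma \ref{cm} and Theorem \ref{mult}, both $\alpha$ and $\bar\alpha$ have multiplicity at least $I_q(n)$ on $C_Q$. The first statement follows from \cite[Theorem 1]{Ta}, and the second from Lemma \ref{rank} and \eqref{Iq}.
\end{proof}

\begin{exa}\label{ex5}
Let $q=Q=5$. Then $C_5$ is the curve of genus $9$ given by
$$y^2=t^{20}+t^{16}+t^{12}+t^8+t^4+1.$$
The characters of order $4$ give $\lambda(\chi)=1\pm2\sqrt{-1}$. These are the eigenvalues on $V_0$. By the proof of Theorem \ref{mult}, they also occur on the other four spaces $V_\beta$, which have dimension $4$ and are isomorphic under the $h_\nu$. Since $D_5$ is $1$ on $\F_5$ and $0$ on $\F_{25}\setminus\F_5$, we have $\#C_5(\F_5)=12$ and $\#C_5(\F_{25})=32$. By \eqref{weil}, the two remaining eigenvalues on each $V_\beta$ with $\beta\ne0$ have sum $-4$, and their squares have sum $6$. So the numerator of the zeta function of $C_5$ is
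$$(1-2T+5T^2)^5(1+4T+5T^2)^4.$$
The ordinary curve $2Y^2=X^3-X$ has trace $2$ over $\F_5$. Hence $2D_5Y^2=X^3-X$ has rank exactly $10$ over $\F_5(t)$.
\end{exa}

\subsection{Explicit points for $j=1728$ and $j=0$}
For these two $j$-invariants we can exhibit the points, and no condition on $n$ is needed. Orbits of one explicit point under a large group were used for other elliptic curves by Concei\c c\~ao \cite{Co} and Ulmer \cite{U2}. For $c\in\F_Q$, put
$$u_c=(t-c)^{Q-1}-1,\qquad v_c=(t-c)^Q.$$

\begin{lem}\label{taxicab}
We have $D_Q=u_c^{Q-1}+v_c^{Q-1}$ for every $c\in\F_Q$.
\end{lem}

\begin{proof}
Let $s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\Gamma$. The substitution $t\mapsto-1/t$ given by $s$ sends $t^Q-t$ to $u_0/v_0$. By \eqref{transform}, it sends $D_Q$ to $D_Q/v_0^{Q-1}$. So \eqref{D} gives the case $c=0$. The general case follows from $D_Q(t-c)=D_Q(t)$.
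\end{proof}

Let $d\in\{3,4\}$ and $p\equiv1\pmod d$. Write $a=u_c^{(Q-1)/d}$ and $b=v_c^{(Q-1)/d}$, so that $a^d+b^d=D_Q$. Direct substitution shows that the point $P_c$ in Table 2 lies in $\mathcal E(\F_Q(t))$. In case (iii) the origin is $(1:-1:0)$.

\begin{center}\small
Table 2. The curves and points in Theorem \ref{points}\\[3pt]
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{ccccc}
\hline
case & $d$ & $m$ & $\mathcal E$ & $P_c$\\
\hline
(i) & $4$ & $2$ & $2D_QY^2=X^3-X$ & $\big(\frac{a^4+b^4}{2a^2b^2},\ \frac{a^4-b^4}{4a^3b^3}\big)$\\
(ii) & $3$ & $2$ & $D_QY^2=X^3+1$ & $\big(a/b,\ v_c^{-(Q-1)/2}\big)$\\
(iii) & $3$ & $3$ & $X^3+Y^3=D_Q$ & $(a,b)$\\
\hline
\end{tabular}
\end{center}

Since $d\mid p-1$, the ring $\Z[\zeta_d]$ acts on $\mathcal E$ by endomorphisms defined over $\F_q(t)$.

\begin{thm}\label{points}
Let $\mathcal E$ and $d$ be as in Table 2, let $p\equiv1\pmod d$, and let $n\geq1$. Then the points $P_c-P_0$, $c\in\F_Q^*$, are linearly independent over $\Z[\zeta_d]$. As $O$ runs over the conjugacy classes of $\F_Q^*$ over $\F_q$, the points
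$$R_O=\sum_{c\in O}(P_c-P_0)$$
lie in $\mathcal E(\F_q(t))$ and are linearly independent over $\Z[\zeta_d]$. In particular,
$$\rank\mathcal E(\F_q(t))\geq \frac{2(q^n-1)}{n}.$$
\end{thm}

\begin{proof}
Let $C=C_{Q,m}$, and let $E_0/\F_q$ be the curve obtained from the equation of $\mathcal E$ by replacing $D_Q$ with $1$. It is ordinary with CM field $K_d=\Q(\zeta_d)$. Over $\F_q(C)$ there is an isomorphism $\mathcal E\to E_0$, given by $(X,Y)\mapsto(X,yY)$ in cases (i) and (ii) and by $(X,Y)\mapsto(X/y,Y/y)$ in case (iii). It turns $P_c$ into a morphism $\phi_c:C\to E_0$, and $\phi_c=\phi_0\circ\tau_{-c}$.

Put $x'=(u_0/v_0)^{(Q-1)/d}$ and $y'=y/v_0^{(Q-1)/m}$. In the three cases, $\phi_0$ is
\begin{equation}\label{phi}
\Big(\frac{x'^4+1}{2x'^2},\ \frac{y'(x'^4-1)}{4x'^3}\Big),\qquad(x',y'),\qquad\Big(\frac{x'}{y'},\ \frac1{y'}\Big).
\end{equation}
In particular, $\phi_0$ is not constant. The functions $x'$ and $y'$ are obtained from the $U$-invariant functions $(t^Q-t)^{(Q-1)/d}$ and $y$ by composing with the element $s$ in the proof of Lemma \ref{taxicab}. Hence $\phi_0$ is invariant under $s^{-1}Us=U^-$. The dilation $h_\nu$ multiplies $x'$ by a $d$-th root of unity and $y'$ by an $m$-th root of unity. By \eqref{phi}, $\phi_0\circ h_\nu=\varepsilon_\nu\circ\phi_0$ for some automorphism $\varepsilon_\nu$ of the curve $E_0$.

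Morphisms $C\to E_0$ over $\overline{\F}_q$, taken modulo constants, form the group $\Hom(\Jac C,E_0)$. We regard the $\phi_c$ as elements of the complex vector space
$$M=\Hom_{\overline{\F}_q}(\Jac C,E_0)\otimes_{\Z[\zeta_d]}\mathbb C.$$
The automorphisms of $C$ act linearly on $M$ by composition. By Lemma \ref{action}, $\sum_{g\in\Gamma}g$ is zero on $\Jac C$, so $M^\Gamma=0$. Each $\varepsilon_\nu$ is a translation composed with a unit of $\End(E_0)=\Z[\zeta_d]$. Thus $\phi_0$ is a nonzero vector of $M$ which is fixed by $U^-$ and is an eigenvector of every $h_\nu$.

Decompose $\phi_0=\sum_{\beta\in\F_Q}\phi^{(\beta)}$, where $\phi^{(\beta)}\circ\tau_{-c}=\psi(\beta c)\phi^{(\beta)}$. If $\phi^{(\beta)}=0$ for all $\beta\neq0$, then $\phi_0$ is fixed by $U$ and $U^-$. It then lies in $M^\Gamma=0$, a contradiction. The $h_\nu$ permute the nontrivial character spaces of $U$ transitively, and they multiply $\phi_0$ by nonzero scalars. Hence $\phi^{(\beta)}\neq0$ for every $\beta\neq0$.

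A relation among the points $P_c-P_0$ gives coefficients $k_c\in\Z[\zeta_d]$, $c\in\F_Q$, with $\sum_ck_c=0$ and $\sum_ck_c\phi_c=0$. Taking components, we get
$$\sum_{c\in\F_Q}k_c\psi(\beta c)=0\qquad\text{for all }\beta\neq0.$$
This also holds for $\beta=0$. By Fourier inversion, all $k_c$ vanish. This proves the first statement.

The $q$-power Frobenius of the constant field sends $P_c$ to $P_{c^q}$, so $R_O\in\mathcal E(\F_q(t))$. The points $R_O$ are independent because the classes $O$ are disjoint. Each class has at most $n$ elements, so there are at least $(q^n-1)/n$ classes.
\end{proof}

\begin{exa}
Let $q=5$. For $n=2$ and $n=4$, the set $\F_Q^*$ has $14$ and $164$ conjugacy classes. So the congruent number curves $2D_{25}Y^2=X^3-X$ and $2D_{625}Y^2=X^3-X$ have ranks at least $28$ and $328$ over $\F_5(t)$. For $n=1$ the points of Theorem \ref{points} generate a subgroup of rank $8$ in the group of rank $10$ found in Example \ref{ex5}.
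\end{exa}

\begin{exa}
Let $q=7$ and $n=1$. The curve $X^3+Y^3=(t^7-t)^6+1$ contains the points
$$P_c=\big(((t-c)^6-1)^2,\ (t-c)^{14}\big),\qquad c\in\F_7,$$
and has rank at least $12$ over $\F_7(t)$.
\end{exa}

\subsection{$p=2$ and $p=3$}
In this subsection $p\in\{2,3\}$, and we make no assumption on the CM field. We use the curve
$$Z_Q:\ t^Q-t=z+z^{-1}$$
over $\F_q$. It is geometrically irreducible, because it is totally ramified over $z=0$. It is a separable double cover of the $t$-line. The group $\F_Q$ acts on it by $\tau_c(t,z)=(t+c,z)$, and the quotient is the $z$-line. So $V(Z_Q)=\bigoplus_\beta V_\beta$ with $V_0=0$.

For $p=2$, curves of this type appear in the work of Gaudry, Hess and Smart \cite{GHS}, and they were used in \cite[Theorem 1]{BDS}. Their connection with elliptic curves is the geometric form of the formulas for Kloosterman sums due to Lachaud and Wolfmann \cite{LW} and to Katz and Livn\'e \cite{KL}. The new step is to keep $E$ and $\F_q$ fixed.

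For $\beta\in\overline{\F}_q^{\,*}$, define an elliptic curve over $\F_q(\beta)$ by
$$E_\beta:\ \begin{cases}Y^2+XY=X^3+\beta^2X&\text{if }p=2,\\ Y^2=X^3+X^2-\beta^2&\text{if }p=3.\end{cases}$$
Its $j$-invariant is $\beta^{-4}$ and $\beta^{-2}$, respectively. Put $\kappa=4$ if $p=2$ and $\kappa=3$ if $p=3$.

\begin{lem}\label{Ebeta}
Let $\beta\in\F_Q^*$ have degree $f$ over $\F_q$. Then $E_\beta$ is ordinary, and its unit root $\alpha_\beta$ over $\F_{q^f}$ satisfies $\alpha_\beta\equiv1\pmod\kappa$ in $\Z_p$. Moreover, $\alpha_\beta$ is an eigenvalue of $F^f$ on $V_\beta$ or on $V_{-\beta}$.
\end{lem}

\begin{proof}
If $p=2$, the line $Y=0$ is tangent to $E_\beta$ at $(\beta,0)$ and passes through the point $(0,0)$ of order $2$. So $(\beta,0)$ has order $4$. If $p=3$, let $X_0\in\F_{q^f}$ be the cube root of $\beta^2$. The line $Y=X$ meets $E_\beta$ only at $(X_0,X_0)$, with multiplicity $3$, so this point has order $3$. Thus $E_\beta$ is ordinary, and $\kappa$ divides $\#E_\beta(\F_{q^f})=(1-\alpha_\beta)(1-\bar\alpha_\beta)$. The factor $1-\bar\alpha_\beta$ is a $p$-adic unit, which gives the congruence.

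Put $\theta=\sum_{i=0}^{en-1}(\beta t)^{p^i}$. On $Z_Q$ we have
$$\theta^p-\theta=\beta(t^Q-t)=\beta(z+z^{-1}),\qquad \theta\circ\tau_c=\theta+\Tr_{Q/p}(\beta c).$$
The first identity shows that
$$(X,Y)=\begin{cases}(\beta z,\ \beta z\theta)&\text{if }p=2,\\ (\theta^2-1,\ \beta(z-z^{-1}))&\text{if }p=3\end{cases}$$
is a nonconstant morphism $Z_Q\to E_\beta$ over $\F_{q^f}$. By the second identity, it is invariant under the group $U_\beta$ of all $\tau_c$ with $\Tr_{Q/p}(\beta c)=0$. Hence the space
$$V(Z_Q)^{U_\beta}=\bigoplus_{a\in\F_p}V_{a\beta}$$
maps onto $V(E_\beta)$, compatibly with $F^f$. Each summand is stable under $F^f$, and $V_0=0$. Since $\F_p^*=\{\pm1\}$, the result follows.
\end{proof}

\begin{thm}\label{small}
Let $p\in\{2,3\}$, and let $E$ be any ordinary elliptic curve over $\F_q$. Then the quadratic twists of $E$ have unbounded rank over $\F_q(t)$.
\end{thm}

\begin{proof}
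The unit root $\alpha$ of $E$ is congruent to $\pm1$ modulo $\kappa$. Replacing $E$ by its quadratic twist over $\F_q$ changes the sign of $\alpha$, and it does not change the family of quadratic twists over $\F_q(t)$. So we may assume that $\alpha\equiv1\pmod\kappa$.

Let $r\geq1$. By Lemma \ref{deuring}(b), there are $j_1,\ldots,j_r\in\overline{\F}_q$, pairwise nonconjugate over $\F_q$, which are $j$-invariants of curves isogenous to $E$ over $\overline{\F}_q$. They are nonzero, because $j=0$ is supersingular for $p=2,3$. Choose $\beta_i$ with $j(E_{\beta_i})=j_i$, and choose $n$ so that all $\beta_i$ lie in $\F_Q$. Let $f_i$ be the degree of $\beta_i$ over $\F_q$. Since $E_{-\beta}=E_\beta$, Lemma \ref{Ebeta} allows us to assume that $\alpha_{\beta_i}$ is an eigenvalue of $F^{f_i}$ on $V_{\beta_i}$.

The curves $E$ and $E_{\beta_i}$ become isogenous over a finite field, and there they have the same unit root. Hence $\alpha_{\beta_i}/\alpha^{f_i}$ is a root of unity in $\Q_p$, so it is $\pm1$. It is congruent to $1$ modulo $\kappa$, and therefore $\alpha_{\beta_i}=\alpha^{f_i}$.

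The $\beta_i$ are pairwise nonconjugate because the $j_i$ are. By Lemma \ref{orbit}, $\mu_{Z_Q}(\alpha)\geq r$. The characteristic polynomial of $F$ has integer coefficients, so $\mu_{Z_Q}(\bar\alpha)\geq r$ as well. By Lemma \ref{rank}, the twist of $E$ by $\F_q(Z_Q)/\F_q(t)$ has rank at least $2r$.
\end{proof}

\subsection{The fields $\F_p(t)$ and $\F_{p^2}(t)$}
Combining the previous subsections, we obtain the following answer to the question in the introduction.

\begin{thm}\label{main}
Let $p$ be a prime.

(a) If $p\not\equiv23\pmod{24}$, there is an ordinary elliptic curve over $\F_p$ whose quadratic twists have unbounded rank over $\F_p(t)$. Such a curve is given in Table 3.

(b) If $p\not\equiv71,119\pmod{120}$, there is an ordinary elliptic curve over $\F_{p^2}$ whose quadratic twists have unbounded rank over $\F_{p^2}(t)$.
\end{thm}

\begin{center}\small
Table 3. The curves in Theorem \ref{main}(a)\\[3pt]
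\begin{tabular}{ccc}
\hline
$p$ & $E$ & CM field\\
\hline
$p=2$ & $Y^2+XY=X^3+X$ & $\Q(\sqrt{-7})$\\
$p\equiv1\pmod4$ & $Y^2=X^3-X$ & $\Q(\sqrt{-1})$\\
$p\equiv3\pmod8$ & $Y^2=X^3+4X^2+2X$ & $\Q(\sqrt{-2})$\\
$p\equiv7\pmod{24}$ & $Y^2=X^3+1$ & $\Q(\sqrt{-3})$\\
\hline
\end{tabular}
\end{center}

\begin{proof}
(a) The rows of Table 3 cover all primes $p\not\equiv23\pmod{24}$. The first curve is $E_\beta$ with $\beta=1$, and Theorem \ref{small} applies to it. The other three equations define curves over $\Q$ with $j=1728$, $8000$ and $0$. They have complex multiplication by the stated fields and good reduction at $p$, and $p$ splits in those fields. Apply Lemma \ref{deuring}(c) and Theorem \ref{five}.

(b) By (a), only $p\equiv23,47\pmod{120}$ need to be considered. Then $p\equiv3,7\pmod{20}$, so $p=\mathfrak p\bar{\mathfrak p}$ splits in $\Q(\sqrt{-5})$. This field has class number $2$, so $\mathfrak p^2=(\pi)$ with $\pi\bar\pi=p^2$. The integer $\pi+\bar\pi$ is prime to $p$. By Lemma \ref{deuring}(a), it is the trace of an ordinary elliptic curve over $\F_{p^2}$. The CM field of this curve is $\Q(\pi)=\Q(\sqrt{-5})$, and Theorem \ref{five} applies.
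\end{proof}

\section{Concluding remarks}

We have shown that the phenomenon found by Tate and Shafarevich also occurs for ordinary elliptic curves, with the curve and the field of constants both fixed. It occurs for all ordinary curves in characteristics $2$ and $3$, and for all ordinary curves with one of five CM fields. These include the congruent number curve and the Mordell curve at every ordinary prime. The primes covered by Theorem \ref{main} have density $7/8$ in part (a) and $15/16$ in part (b).

Some questions remain open. Our method gives no ordinary elliptic curve over $\F_p$ with the required property when $p\equiv23\pmod{24}$. It gives none over any finite field of characteristic $p\equiv71,119\pmod{120}$, since such primes are inert in all five fields. More generally, for $p\geq5$ we do not know whether the quadratic twists of every ordinary elliptic curve have unbounded rank. Finally, for fixed $q$ our lower bounds have order $\sqrt{\delta}/\log\delta$, where $\delta=\deg D_Q$, whereas supersingular curves reach the order $\delta/\log\delta$. It would be interesting to determine the true order of growth in the ordinary case.

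\begin{thebibliography}{99}

\bibitem{BEW} B. C. Berndt, R. J. Evans, K. S. Williams, \emph{Gauss and Jacobi Sums}, Wiley, New York, 1998.

\bibitem{BC} M. Biswas, B. Creutz, Arbitrary finite subgroups of Tate--Shafarevich groups over function fields, arXiv:2612.19829.

\bibitem{BGST} H. Borges, J. P. Guardieiro, C. Salgado, J. Top, Tate--Shafarevich results for quartic twists in characteristic $2$, arXiv:2405.13408.

\bibitem{BDS} I. I. Bouw, C. Diem, J. Scholten, Ordinary elliptic curves of high rank over $\overline{\F}_p(x)$ with constant $j$-invariant, Manuscripta Math. 114 (2004), 487--501.

\bibitem{Co} R. P. Concei\c c\~ao, Elliptic curves with a large set of integral points over function fields, Acta Arith. 161 (2013), 327--349.

\bibitem{De} M. Deuring, Die Typen der Multiplikatorenringe elliptischer Funktionenk\"orper, Abh. Math. Sem. Hansischen Univ. 14 (1941), 197--272.

\bibitem{Di} L. E. Dickson, A fundamental system of invariants of the general modular linear group with a solution of the form problem, Trans. Amer. Math. Soc. 12 (1911), 75--98.

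\bibitem{DS} C. Diem, J. Scholten, Ordinary elliptic curves of high rank over $\overline{\F}_p(x)$ with constant $j$-invariant II, J. Number Theory 124 (2007), 31--41.

\bibitem{El} N. D. Elkies, Mordell--Weil lattices in characteristic $2$, I: Construction and first properties, Internat. Math. Res. Notices 1994, no. 8, 343--361.

\bibitem{GHS} P. Gaudry, F. Hess, N. P. Smart, Constructive and destructive facets of Weil descent on elliptic curves, J. Cryptology 15 (2002), 19--46.

\bibitem{GU} R. Griffon, D. Ulmer, On the arithmetic of a family of twisted constant elliptic curves, Pacific J. Math. 305 (2020), 597--640.

\bibitem{Gu} J. P. Guardieiro, The ranks of twists of an elliptic curve in characteristic $3$, arXiv:2507.16785.

\bibitem{Ka} N. M. Katz, Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums, in: \emph{Automorphic Forms, Representation Theory and Arithmetic (Bombay, 1979)}, Tata Inst. Fund. Res., Bombay, 1981, 165--246.

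\bibitem{KL} N. M. Katz, R. Livn\'e, Sommes de Kloosterman et courbes elliptiques universelles en caract\'eristiques $2$ et $3$, C. R. Acad. Sci. Paris S\'er. I Math. 309 (1989), 723--726.

\bibitem{Ko} N. Koblitz, Gamma function identities and elliptic differentials on Fermat curves, Duke Math. J. 45 (1978), 87--99.

\bibitem{LW} G. Lachaud, J. Wolfmann, The weights of the orthogonals of the extended quadratic binary Goppa codes, IEEE Trans. Inform. Theory 36 (1990), 686--692.

\bibitem{Ta} J. Tate, Endomorphisms of abelian varieties over finite fields, Invent. Math. 2 (1966), 134--144.

\bibitem{TS} J. Tate, I. R. Shafarevich, The rank of elliptic curves, Dokl. Akad. Nauk SSSR 175 (1967), 770--773.

\bibitem{U1} D. Ulmer, Elliptic curves with large rank over function fields, Ann. of Math. (2) 155 (2002), 295--315.

\bibitem{U2} D. Ulmer, Explicit points on the Legendre curve, J. Number Theory 136 (2014), 165--194.

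\bibitem{Wa} W. C. Waterhouse, Abelian varieties over finite fields, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 521--560.

\end{thebibliography}

\end{document}
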